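# Isotropic subspaces of real skew-symmetric forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that any $m$ skew-symmetric forms on $\mathbb R^n$ vanish on a common $k$-dimensional subspace as soon as $n\ge\frac12(k-1)m+O_k(\log m)$. For each fixed $k$, the real threshold is therefore asymptotic to the complex one, and is half of the elementary bound. The same holds for arbitrary odd functions of two unit vectors, which solves the generalized Rattray problem for every $k$ up to a logarithmic term. The proof detects an Euler class in Lubin–Tate cohomology by means of integrals over a torus.

> Between two truths of the real domain, the easiest and shortest path quite often passes through the complex domain.
>
> *Paul Painlevé*

## 1. Introduction

### 1.1. Real versus complex isotropy

For a field $F$, let $N^F_{k,m}$ be the least $n$ such that any $m$ alternating bilinear forms on $F^n$ have a common totally isotropic subspace of dimension $k$. Buhler, Gupta and Harris [BGH] considered this function over arbitrary fields and determined it over $\mathbb C$. For $m\ge 2$ the answer is the one predicted by counting dimensions. Over $\mathbb R$ their formula fails, as the quaternions show. Already for $k=2$ (see [GQ]), the real problem is tied to immersions and embeddings of projective spaces. For $k\ge3$, to our knowledge, even the leading term of $N^{\mathbb R}_{k,m}$ as $m\to\infty$ was not known.

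The question has a nonlinear counterpart. Call a continuous function $f\colon S^{n-1}\times S^{n-1}\to\mathbb R$ *odd* if it is odd in each variable. Let $N^{\rm odd}_{k,m}$ be the least $n$ such that, for any odd functions $f_1,\dots,f_m$, there is an orthonormal frame $e_1,\dots,e_k$ with
$$f_l(e_a,e_b)=0\qquad\text{for all } l \text{ and all } a<b.$$
Finding this number is the *generalized Rattray problem*, posed by Blagojević and Karasev [BK] as an extension of Rattray's theorem [Ra].

For $k,m\ge2$ the three numbers satisfy
$$k+\Big\lceil \frac{(k-1)m}2\Big\rceil=N^{\mathbb C}_{k,m}\le N^{\mathbb R}_{k,m}\le N^{\rm odd}_{k,m}\le (k-1)(m+1)+1. \tag{1}$$
The first inequality is a dimension count (Lemma 4.4.1). For the last one, choose the vectors one at a time. The vector $e_b$ has to annihilate $(b-1)(m+1)$ odd functions on the sphere, so the Borsuk–Ulam theorem applies.

The two ends of (1) differ asymptotically by a factor of $2$. We show that the lower end is the correct one.

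**1.1.1. Theorem.** *For all $k,m\ge2$,*
$$N^{\rm odd}_{k,m}\le \frac{(k-1)m}2+65\,k\,6^k\log_2 m .$$

**1.1.2. Corollary.** *For each fixed $k\ge2$,*
$$N^{\mathbb R}_{k,m}=\frac{(k-1)m}2+O_k(\log m),\qquad N^{\rm odd}_{k,m}=\frac{(k-1)m}2+O_k(\log m).$$
*Moreover, $N^{\mathbb R}_{k,m}/N^{\mathbb C}_{k,m}\to1$ as $m\to\infty$, uniformly in the range $2\le k\le\frac13\log_2m$.* ∎

### 1.2. Applications, exact values, and earlier work

For $k=2$, Theorem 1.1.1 is, up to the constant, the non-immersion theorem of Davis [Da]. He proved it in Brown–Peterson theory, following Astey [A], and its relevance to the Rattray problem is pointed out in [BK]. The idea of taking Euler classes in a complex oriented theory comes from [A] and [Da], which treat a product of two projective spaces.

For general $k$, the known criteria [BK, Mu] use Stiefel–Whitney classes. For $m=2^s-1$, the class of the bundle that we use yields only the right-hand side of (1); see Remark 5.1.1.

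Theorem 1.1.1 also applies to symmetric functions.

**1.2.1. Corollary.** *Let $k,m\ge2$ and $n\ge\frac12(k-1)m+65k6^k\log_2m$.*

1. *Any $m$ quadratic forms on $\mathbb R^n$ are simultaneously diagonal in an orthonormal basis of some $k$-dimensional subspace.*
2. *For any $m$ odd continuous maps $S^{n-1}\to S^{n-1}$, there is an orthonormal $k$-frame which each of them sends to an orthonormal frame.*

*Assertion 1 is false if $n\le\frac12(k-1)m$.*

For some values of $m$, Stiefel–Whitney classes are enough to determine $N^{\mathbb R}_{k,m}$ for all $k$.

**1.2.2. Theorem.** *Let $k\ge2$, $m\ge1$ and $g=2^{\lfloor\log_2(m+1)\rfloor}$. Then*
$$N^{\mathbb R}_{k,m}\le N^{\rm odd}_{k,m}\le g(k-1)+1 .$$
*Both inequalities are equalities if $m\le6$, and if $m=2^s-3$ or $m=2^s-2$ with $s\ge3$.*

The upper bound here rests on a parity argument with Dyson's identity that is already used for mass partitions; see [MSZ] and [Mu]. We add the application to skew forms and the matching examples.

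We do not determine the asymptotics of $N^{\mathbb R}_{k,m}$ for general $m$ when $k$ is large compared with $\log m$; see Subsection 5.3.

### 1.3. Plan of the paper

Section 2 bounds the power of $2$ that can divide the central coefficients of a multiple of a power of the Vandermonde polynomial. Section 3 relates the Lubin–Tate cohomology of a product of projective spaces to a regular local ring. In Section 4 we show that a counterexample to Theorem 1.1.1 would give a relation in this ring that violates the bound of Section 2. Section 5 contains the proof of Theorem 1.2.2 and comments on the error term.

### 1.4. Conventions

An integer $k\ge2$ is fixed throughout, and $q=2^k-1$. Logarithms are to base $2$. We write $\mathbb Z_2$ for the $2$-adic integers and $v$ for the $2$-adic valuation. We put
$$x=(x_1,\dots,x_k),\qquad V=\prod_{a<b}(x_a-x_b),\qquad \mathbf 1=(1,\dots,1),$$
and $(x^\nu)$ denotes the ideal $(x_1^\nu,\dots,x_k^\nu)$. The coefficient of a monomial $x^\eta$ in $p$ is written $[x^\eta]p$. A statement followed directly by ∎ is quoted or immediate.

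## 2. Elements of constant term calculus

### 2.1. The torus pairing

Fix an integer $g\ge1$. For polynomials $p,p'$ put
$$\langle p,p'\rangle=\frac1{(2\pi i)^k}\int_{T^k}p(x)\,p'(x^{-1})\prod_{a\ne b}\Big(1-\frac{x_a}{x_b}\Big)^g\,\frac{dx_1}{x_1}\cdots\frac{dx_k}{x_k},$$
where $T^k$ is the unit torus. The weight equals $\pm V^{2g}/(x_1\cdots x_k)^{g(k-1)}$. Hence
$$\langle p,x^\eta\rangle=\pm\,[x^{\eta+g(k-1)\mathbf 1}]\;V^{2g}p. \tag{2}$$
The pairing thus takes integer values on monomials, and it extends to a $\mathbb Z_2$-bilinear form on $\mathbb Z_2[x]$. Dyson's identity (see [Go]) states that
$$\langle1,1\rangle=\frac{(kg)!}{(g!)^k}. \tag{3}$$

### 2.2. Nonsymmetric Jack polynomials

For $\eta\in\mathbb Z_{\ge0}^k$ set
$$\tilde\eta_a=\eta_a-g\big(\#\{b<a:\eta_b\ge\eta_a\}+\#\{b>a:\eta_b>\eta_a\}\big).$$
For $a<b$, put $r_{ab}=\tilde\eta_a-\tilde\eta_b$ if $\eta_a\ge\eta_b$, and $r_{ab}=\tilde\eta_b-\tilde\eta_a-1$ otherwise. These are integers, and
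$$g\le r_{ab}\le|\eta|+g(k-1).$$

**2.2.1. Theorem** (Opdam [O]; see [BF, Proposition 2.4]). *The nonsymmetric Jack polynomials $E_\eta$, $|\eta|=J$, with parameter $1/g$ form an orthogonal basis of the homogeneous polynomials of degree $J$ over $\mathbb Q$. This basis is unitriangular with respect to the suitably ordered monomials, and*
$$\langle E_\eta,E_\eta\rangle=\prod_{a<b}\binom{r_{ab}+g}{g}\Big/\binom{r_{ab}}{g}.\qquad ∎$$

Let $\Lambda_J$ be the module of homogeneous polynomials of degree $J$ over $\mathbb Z_2$. Let $\Delta_J$ be the Gram determinant of its monomial basis.

**2.2.2. Corollary.** *The integer $\Delta_J$ is nonzero, and*
$$v(\Delta_J)\le \binom k2\log(J+kg)\cdot\operatorname{rk}\Lambda_J.$$

*Proof.* By unitriangularity, $\Delta_J=\prod_{|\eta|=J}\langle E_\eta,E_\eta\rangle$. By Kummer's theorem, a binomial coefficient with upper index $r$ has valuation at most $\log r$. Apply this to the numerators in Theorem 2.2.1. The denominators are positive integers and can only lower the valuation. ∎

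### 2.3. A divisibility bound

**2.3.1. Proposition.** *Let $P\in\mathbb Z_2[x]$ be homogeneous of degree $j\ge1$ and nonzero modulo $2$. Let $\nu>g(k-1)+2kj$ and $s\ge0$. If $V^{2g}P\in(2^s)+(x^\nu)$, then*
$$s\le k^2\log(2kj+kg).$$

*Proof.* Put $J=2kj$. Multiplication by $P$ is injective modulo $2$, so $P\Lambda_{J-j}$ is a direct summand of $\Lambda_J$. It has at least half the rank, since
$$\frac{\operatorname{rk}\Lambda_{J-j}}{\operatorname{rk}\Lambda_J}=\prod_{i=1}^{k-1}\Big(1-\frac j{J+i}\Big)\ge1-\frac{k-1}{2k}>\frac12 .$$

If $p\in P\Lambda_{J-j}$, then $V^{2g}p\in(2^s)+(x^\nu)$. For $|\eta|=J$, every exponent of the monomial in (2) is less than $\nu$. Hence $\langle p,\Lambda_J\rangle\subset2^s\mathbb Z_2$.

Extend a basis of $P\Lambda_{J-j}$ to a basis of $\Lambda_J$. At least half of the rows of the resulting Gram matrix are divisible by $2^s$. Thus $v(\Delta_J)\ge\frac s2\operatorname{rk}\Lambda_J$, and Corollary 2.2.2 gives $s\le k(k-1)\log(J+kg)$. ∎

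## 3. Elements of Lubin–Tate cohomology

### 3.1. Euler classes of sign representations

Let $E$ be the Lubin–Tate cohomology theory attached to the Honda formal group law of height $k$ over $\mathbb F_2$; see [LT, Re]. It is multiplicative, complex oriented and $2$-periodic, with
$$E^0=\mathbb Z_2[[u_1,\dots,u_{k-1}]],\qquad E^1=0 .$$
We use periodicity to place all Euler classes in degree $0$. The formal group law $\mathcal F$ of $E$ is the universal deformation. We need two properties of its $2$-series $[2](z)$:

- the coefficients of $z^i$ with $i<2^k$ generate the maximal ideal of $E^0$;
- the coefficient of $z^{2^k}$ is a unit.

Let $G=\{\pm1\}^k$. Let $L_a$ be the complex line on which $G$ acts through its $a$-th factor, and let $x_a=e(L_a)\in E^0(BG)$ be its Euler class.

**3.1.1. Theorem** (see [HKR, Section 5]). *We have $E^1(BG)=0$ and*
$$A:=E^0(BG)=E^0[[x_1,\dots,x_k]]\big/\big([2](x_1),\dots,[2](x_k)\big).$$
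*This is a complete local ring, free of finite rank over $E^0$.* ∎

For $\gamma\in\mathbb F_2^k$, let $x_\gamma\in A$ be the Euler class of $\bigotimes_aL_a^{\gamma_a}$. It is the $\mathcal F$-sum of those $x_a$ for which $\gamma_a=1$. Put
$$\theta=\prod_{\gamma\ne0}x_\gamma .$$

The formal difference $z-_{\mathcal F}w$ vanishes for $z=w$ and has linear part $z-w$, so it is a unit multiple of $z-w$. Consequently
$$x_{\gamma+\gamma'}=\text{unit}\cdot(x_\gamma-x_{\gamma'}). \tag{4}$$
In particular, the representation
$$U_g=\bigoplus_{a<b}(L_a\otimes L_b)^{\oplus2g}$$
has Euler class
$$e(U_g)=\text{unit}\cdot V^{2g}. \tag{5}$$

### 3.2. The ring of level structures

Apply Weierstrass division in $A[[z]]$ to divide $[2](z)$ by
$$\Pi(z)=\prod_{\gamma\in\mathbb F_2^k}(z-x_\gamma).$$
Let $I\subset A$ be the ideal generated by the coefficients of the remainder. The quotient $D=A/I$ is Drinfeld's ring of level structures. Its regularity is due to Drinfeld [Dr, Section 4]. We include a short proof of the facts we use.

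**3.2.1. Lemma.**

1. *$\theta I=0$.*
2. *$D$ is a regular local ring of dimension $k$ with maximal ideal $\mathfrak m=(x_1,\dots,x_k)$.*
3. *In $D$, the element $\theta$ is a unit multiple of $2$, and $2\in\mathfrak m^q\setminus\mathfrak m^{q+1}$.*

*Proof.* Let $K$ be the fraction field of $E^0$. The scheme $\mathcal G=\operatorname{Spec}E^0[[z]]/([2](z))$ is a finite flat commutative group scheme of order $2^k$, killed by $2$, and $\operatorname{Spec}A=\mathcal G^k$. Since $K$ has characteristic zero, $\mathcal G_K$ is étale. Hence $A\subset A\otimes K$ is reduced, and $\mathcal G(\bar K)\cong\mathbb F_2^k$.

(1) The remainder has degree less than $2^k$ and vanishes at the $2^k$ elements $x_\gamma$. By (4), their differences are invertible in $A[1/\theta]$, so the remainder is zero over that ring. Thus $\theta f$ is nilpotent for each $f\in I$, and therefore zero.

(2) Modulo $x_1,\dots,x_k$, the ring $A$ becomes $E^0$ and $\Pi$ becomes $z^{2^k}$. The first property of the $2$-series then gives $D/(x_1,\dots,x_k)=\mathbb F_2$.

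A basis of $\mathcal G(\bar K)$ defines an $E^0$-algebra map $A\to\bar K$ that does not kill $\theta$. By part 1, it factors through $D$. So the finite map $E^0\to D$ is injective, and $\dim D=k$. As $\mathfrak m$ has $k$ generators, $D$ is regular.

(3) In $D[[z]]$ we have $[2](z)=\Pi(z)w(z)$. Reducing modulo $\mathfrak m$ and using the second property of the $2$-series, we see that $w(0)$ is a unit. Comparing the coefficients of $z$ gives $2=\pm\theta\,w(0)$. Finally, $x_\gamma\equiv\sum_a\gamma_ax_a \pmod{\mathfrak m^2}$, so each of the $q$ factors of $\theta$ has order exactly $1$. Orders add in a regular local ring. ∎

**3.2.2. Corollary.** *There is a series $\phi\in\mathbb Z_2[[x]]$ such that*
$$D=\mathbb Z_2[[x]]/(2-\phi).$$
*It has no terms of degree less than $q$, and its part $\phi_q$ of degree $q$ is nonzero modulo $2$.*

*Proof.* The map $\mathbb Z_2[[x]]\to D$ is onto, because $D$ is complete, has residue field $\mathbb F_2$, and has maximal ideal generated by the $x_a$. Since $2\in\mathfrak m^q$, the element $2$ is the image of a series $\phi\in(x_1,\dots,x_k)^q$. Since $2\notin\mathfrak m^{q+1}$, the form $\phi_q$ is not divisible by $2$.

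As $q\ge2$, the ring $\mathbb Z_2[[x]]/(2-\phi)$ is regular local of dimension $k$, hence a domain. Its surjection onto the $k$-dimensional ring $D$ is therefore an isomorphism. ∎

### 3.3. Products of spheres

Fix $\nu\ge1$. Let $S(\nu L_a)=S^{2\nu-1}$ be the unit sphere of $L_a^{\oplus\nu}$, and put
$$X_j=S(\nu L_1)\times\dots\times S(\nu L_j),\qquad 0\le j\le k .$$
Let $M_j$ be the sum of the groups $E^0$ and $E^1$ of the Borel construction $EG\times_GX_j$. Let $\rho_j\colon A\to M_j$ be the pull-back.

The kernel of $\rho_j$ contains the ideal $I_j=(x_1^\nu,\dots,x_j^\nu)$. It may be larger, since the $x_a^\nu$ do not form a regular sequence in $A$. The next lemma bounds the discrepancy independently of $\nu$.

**3.3.1. Lemma.** *With $c_j=\frac12(3^j-1)$, we have*
$$\theta^{c_j}\ker\rho_j\subset I_j,\qquad \theta^{c_j}M_j\subset\operatorname{im}\rho_j .$$

*Proof.* For $j=0$, the map $\rho_0$ is an isomorphism. Assume the claim for some $j<k$, and write $c=c_j$ and $y=x_{j+1}^\nu$. The sphere bundle $\pi\colon X_{j+1}\to X_j$ gives the Gysin exact sequence of $A$-modules
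$$M_j\xrightarrow{\,y\,}M_j\xrightarrow{\pi^*}M_{j+1}\xrightarrow{\,\partial\,}M_j\xrightarrow{\,y\,}M_j .$$

Suppose $\rho_{j+1}(f)=0$. Then $\rho_j(f)=y\mu$ for some $\mu\in M_j$, and $\theta^c\mu=\rho_j(h)$ for some $h\in A$. So $\theta^cf-yh\in\ker\rho_j$, whence $\theta^{2c}f\in I_{j+1}$.

Now take $\mu\in M_{j+1}$, and write $\theta^c\partial\mu=\rho_j(h)$. Then $yh\in\ker\rho_j$, so $\theta^cyh\in I_j$. By Lemma 3.2.1(2), the sequence $x_1^\nu,\dots,x_{j+1}^\nu$ is regular in $D$. Hence $\theta^ch\in I_j+I$, and Lemma 3.2.1(1) gives $\theta^{c+1}h\in I_j$.

It follows that $\partial(\theta^{2c+1}\mu)=0$, so $\theta^{2c+1}\mu\in\pi^*M_j$. Therefore $\theta^{3c+1}\mu\in\operatorname{im}\rho_{j+1}$. Since $c_{j+1}=3c+1$, this completes the induction. ∎

**3.3.2. Corollary.** *If there is a continuous $G$-equivariant map $X_k\to U_g\setminus\{0\}$, then*
$$2^{3^k}V^{2g}\in(x^\nu)D .$$

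*Proof.* Such a map is a nowhere vanishing section of the bundle induced by $U_g$ on $EG\times_GX_k$. Hence $\rho_k(e(U_g))=0$. By (5) and Lemma 3.3.1, $\theta^{3^k}V^{2g}\in I_k$. Pass to $D$ and use Lemma 3.2.1(3). ∎

## 4. Proof of Theorem 1.1.1

### 4.1. From a relation in $D$ to divisibility

**4.1.1. Lemma.** *Suppose that $2^cV^{2g}\in(x^\nu)D$, and let $t\ge c\ge1$. Then there is a homogeneous polynomial $P\in\mathbb Z_2[x]$ of degree $qt$, nonzero modulo $2$, such that*
$$V^{2g}P\in(2^{t+1-c})+(x^\nu).$$

*Proof.* The ring $R=\mathbb Z_2[x]/(x^\nu)$ is graded and free over $\mathbb Z_2$. By Corollary 3.2.2, there is $h\in R$ with $2^cV^{2g}=(2-\phi)h$. The element $\phi$ is nilpotent in $R$, so in $R\otimes\mathbb Q$ we have
$$h=2^cV^{2g}\sum_{i\ge0}\frac{\phi^i}{2^{i+1}} .$$

Let $P$ be the homogeneous part of degree $qt$ of the series
$$\sum_{i=0}^t2^{t-i}\phi^i\in\mathbb Z_2[[x]].$$
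Then $P\equiv\phi_q^t\not\equiv0\pmod 2$. For $i>t$, the series $\phi^i$ has no terms of degree $qt$. Hence the part of $h$ of degree $\deg V^{2g}+qt$ equals $2^{c-t-1}V^{2g}P$. This part lies in $R$, which is the assertion. ∎

### 4.2. A theorem of Borsuk–Ulam type

**4.2.1. Theorem.** *Let $g\ge1$ and*
$$\nu\ge g(k-1)+32\,k\,6^k\log(2g).$$
*Then every continuous $G$-equivariant map $(S^{2\nu-1})^k\to U_g$ has a zero.*

*Proof.* Put $\ell=\log(2g)\ge1$ and $t=\lceil12\cdot3^k\ell\rceil$. Then $t\le16\cdot3^k\ell$, and so $\nu>g(k-1)+2kqt$.

Suppose that some equivariant map has no zero. By Corollary 3.3.2, Lemma 4.1.1 applies with $c=3^k$. Proposition 2.3.1, with $j=qt$, then gives
$$t+1-3^k\le k^2\log(2kqt+kg). \tag{6}$$

The left-hand side of (6) exceeds $11\cdot3^k\ell$. To bound the right-hand side, note that
$$2kqt+kg\le k\,2^{k+1}\,t\cdot2g,\qquad \log(k2^{k+1})\le2k,\qquad \log t\le4+2k+\ell .$$
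Since $k^3\le3^k$, the right-hand side is at most
$$k^2(4k+4+2\ell)\le10k^3\ell\le10\cdot3^k\ell .$$
This contradicts (6). ∎

### 4.3. Proof of Theorem 1.1.1

Let $g=\lceil(m+1)/4\rceil$, let $\nu$ be the least integer allowed by Theorem 4.2.1, and put $n=2\nu$.

Take odd functions $f_1,\dots,f_m$ on $S^{n-1}\times S^{n-1}$. Let $f_{m+1}$ be the inner product, and put $f_l=0$ for $m+1<l\le4g$. As a real representation, $U_g$ is the sum over $a<b$ of $4g$ copies of the character $\varepsilon\mapsto\varepsilon_a\varepsilon_b$. Thus
$$(e_1,\dots,e_k)\longmapsto\big(f_l(e_a,e_b)\big)_{a<b,\ l\le4g}$$
is an equivariant map $(S^{n-1})^k\to U_g$. By Theorem 4.2.1 it has a zero. This zero is an orthonormal frame of the required kind, so $N^{\rm odd}_{k,m}\le n$.

We have $2g\le\frac12(m+4)$, and also $2g\le m$ because $m\ge2$. Therefore
$$n\le2g(k-1)+64k6^k\log m+2\le\frac{(k-1)m}2+65k6^k\log m .\qquad ∎$$

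### 4.4. Lower bounds

**4.4.1. Lemma.** *Let $F=\mathbb R$ or $\mathbb C$. If $n<k+\frac12(k-1)m$, then some $m$ alternating forms on $F^n$ have no common isotropic $k$-subspace.*

*Proof.* We may assume $n\ge k$. Vanishing on a given $k$-subspace imposes $m\binom k2$ independent linear conditions on an $m$-tuple of forms. The Grassmannian has dimension $k(n-k)<m\binom k2$. So the manifold of pairs (tuple, isotropic subspace) has smaller dimension than the space of tuples, and its projection is not onto. ∎

*Proof of Corollary 1.2.1.* For assertion 1, apply Theorem 1.1.1 to the polar bilinear forms. For assertion 2, apply it to the inner products of $\psi_l(e)$ and $\psi_l(e')$, where $\psi_l$ are the given maps.

For the last claim, repeat the argument of Lemma 4.4.1 with symmetric forms and orthonormal frames. A frame imposes $m\binom k2$ independent conditions. If $k\le n\le\frac12(k-1)m$, the frames form a manifold of dimension $nk-\binom{k+1}2<m\binom k2$. ∎

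## 5. Concluding remarks

### 5.1. Exact values

*Proof of Theorem 1.2.2.* Put $n=g(k-1)+1$, and note that $m+1\le2g-1$. As in Subsection 4.3, the given functions, the inner product and some zero functions define a section of
$$\bigoplus_{a<b}(\lambda_a\otimes\lambda_b)^{\oplus(2g-1)}$$
over $(\mathbb RP^{n-1})^k$, where the $\lambda_a$ are the tautological real line bundles. The top Stiefel–Whitney class of this bundle is $V^{2g-1}\in\mathbb F_2[x]/(x^n)$. It suffices to show that this class is nonzero.

Let $\delta=(k-1,\dots,1,0)$. Over $\mathbb Z$, expand one factor $V$ of $V^{2g}$ as a determinant and use the antisymmetry of $V^{2g-1}$. Together with (2) and (3), this gives
$$[x^{g(k-1)\mathbf 1-\delta}]\,V^{2g-1}=\frac1{k!}[x^{g(k-1)\mathbf 1}]\,V^{2g}=\pm\frac{(kg)!}{k!\,(g!)^k}.$$
Let $\alpha(k)$ be the binary digit sum of $k$. Since $g$ is a power of $2$, Legendre's formula shows that this number has valuation
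$$(kg-\alpha(k))-(k-\alpha(k))-k(g-1)=0 .$$
All exponents of the monomial are less than $n$. The class is therefore nonzero, which proves the upper bound.

For the equalities, we exhibit $m$ skew forms on $\mathbb R^{g(k-1)}$ with no common isotropic $k$-subspace.

- For $m=1,2$ we have $g=2$, and a symplectic form on $\mathbb R^{2k-2}$ suffices.
- For $3\le m\le6$ we have $g=4$. Take the three Kähler forms of $\mathbb H^{k-1}$. If $W$ is isotropic, then $W,\mathbf iW,\mathbf jW,\mathbf kW$ are mutually orthogonal, so $\dim W\le k-1$.
- For $m=2g-2$, use Lemma 4.4.1.
- For $m=2g-3$ with $g\ge4$, use the following inequality with $\mu=g-2$:
$$N^{\mathbb R}_{k,2\mu+1}\ge(\mu+2)(k-1)+1\qquad(\mu\ge1). \tag{7}$$

To prove (7), let $n'=k-1+\lceil\frac12\mu(k-1)\rceil$. Lemma 4.4.1 gives $\mu$ complex alternating forms on $\mathbb C^{n'}$ with no isotropic $k$-subspace. Take their real and imaginary parts together with the Kähler form. A real subspace $W$ isotropic for these $2\mu+1$ forms is orthogonal to $iW$. Hence $W\oplus iW$ is a complex isotropic subspace of complex dimension $\dim_{\mathbb R}W$. So $\dim_{\mathbb R}W<k$, while $2n'\ge(\mu+2)(k-1)$. ∎

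**5.1.1. Remark.** For $m=2^s-1$, the Stiefel–Whitney class of the bundle with multiplicity $m+1$ is $V^{2^s}=V(x_1^{2^s},\dots,x_k^{2^s})$ modulo $2$. It lies in $(x^n)$ for every $n\le(k-1)(m+1)$. For these $m$, the whole improvement over (1) in Theorem 1.1.1 is invisible to this class.

### 5.2. The logarithmic term

The logarithm in Theorem 1.1.1 cannot be replaced by a function of smaller order, at least for $k=2$.

Let $s\ge2$, $n=2^s$ and $m=2n-2-s$. By the immersion theorem [C], $\mathbb RP^{n-1}$ immerses in $\mathbb R^m$. Regard the immersion as an even map $\iota\colon S^{n-1}\to\mathbb R^m$. The components of
$$(e,e')\mapsto d\iota_e\big(e'-(e\cdot e')e\big)$$
are odd functions with no common zero on orthonormal pairs. Hence
$$N^{\rm odd}_{2,m}>n>\tfrac12m+\tfrac12\log m .$$
We do not know whether the logarithm is needed for $k\ge3$.

### 5.3. Subspaces of large dimension

The dependence on $k$ in our proof is at least exponential, because $2$ has order $2^k-1$ in the ring $D$. When $k$ is large compared with $\log m$, the bounds (1), (7) and Theorem 1.2.2 are all that we prove. The first value of $m$ that they leave undecided is $m=7$, where they give
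$$5(k-1)+1\le N^{\mathbb R}_{k,7}\le8(k-1)+1 .$$
It remains open whether $N^{\mathbb R}_{k,m}/N^{\mathbb C}_{k,m}\to1$ as $m\to\infty$ uniformly in all $k$.
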